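\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mes}{\mathcal{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}

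\title[Wave operators with large critical potentials]{Structure formulas for wave operators with large scaling-critical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Beceanu--Schlag structure formula for the wave operators of $-\Delta+V$ in $\R^3$ for all real $V$ in a scaling and translation invariant space containing $\dot B^{1/2}$, provided zero energy is regular. No smallness is assumed. In particular, the wave operators are bounded on every $L^p$ if $|V(x)|\les\la x\ra^{-2-\delta}$. An example shows that the exponents $\frac12$ and $2$ cannot be lowered.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper determines how much decay of the potential is needed for the structure formula for the wave operators
\[
W_\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_0},\qquad H_0=-\Delta,\quad H=H_0+V,
\]
in $\R^3$. With $A_j=\{2^j\le|x|\le2^{j+1}\}$, let
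\[
\|V\|_{B^\beta}=\|\one_{[|x|\le1]}V\|_2+\sum_{j\ge0}2^{j\beta}\|\one_{A_j}V\|_2,\qquad
\|V\|_{\dot B^\beta}=\sum_{j\in\mathbb Z}2^{j\beta}\|\one_{A_j}V\|_2 .
\]
The space $\dot B^{1/2}$ is critical for the scaling $V\mapsto s^2V(s\,\cdot)$. We work in a larger space. An \emph{atom of radius $\rho$} is a function $F$ supported in a ball of radius $\rho$, with any center, such that $\|F\|_2\le\rho^{-1/2}$. Set
\[
\|V\|_{\cA}=\inf\Big\{\sum_j|c_j| \;:\; V=\sum_jc_jF_j,\ \ F_j\text{ atoms}\Big\}.
\]
This is a block space in the sense of \cite{BRV}. Its norm is invariant under the critical scaling and under all isometries, and
\[
B^\beta\subset B^{1/2}\subset\dot B^{1/2}\subset\cA\subset L^{3/2,1}\qquad(\beta\ge\tfrac12).
\]
As in \cite{BS1}, zero energy is called \emph{regular} (neither an eigenvalue nor a resonance) if $f=-(-\Delta)^{-1}Vf$ has no nonzero solution in $L^\infty$.

Yajima \cite{Yaj} proved that $W_\pm$ are bounded on $L^p$, $1\le p\le\infty$, when zero energy is regular and $V$ decays faster than $\la x\ra^{-5}$. Beceanu \cite{Bec2} stated a structure formula, as an integral over isometries, for $V\in\dot B^{1/2}$. That paper contains inaccuracies. The corrected theorem of Beceanu and Schlag \cite[Theorem 1.1]{BS1} requires $V\in B^\beta$ with $\beta>1$, which corresponds to decay faster than $\la x\ra^{-5/2}$. In \cite{BS2} the same authors treat potentials which are small both in $\dot B^{1/2}$ and in a second scaling invariant norm, which is not a pure decay condition. They also remark there that $\beta=1$ is within reach of their method. They leave the case $\dot B^{1/2}$ open and raise the possibility that $\beta=1$ is the true threshold; see also \cite{Sch}. We refer to \cite{CMY} for a recent account of the $L^p$ theory, including singular thresholds.

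Our main result gives the conclusions of \cite[Theorem 1.1]{BS1} on all of $\cA$. Let $S_\omega x=x-2(x\cdot\omega)\omega$. We write $g\in L^1_\omega\mes_yL^\infty_x$ if $g(x,dy,\omega)=m(x,y,\omega)\mu_\omega(dy)$, where $m$ is Borel, $|m|\le1$, and $\mu_\omega$ is a measurable family of positive measures with $\int_{\Sph^2}\mu_\omega(\R^3)\,d\omega<\infty$. The norm of $g$ is the infimum of these integrals.

\begin{theorem}\label{thm:main}
Let $V\in\cA$ be real-valued, for instance $V\in\dot B^{1/2}$, and let zero energy be regular for $H$. Then there are $g_\pm\in L^1_\omega\mes_yL^\infty_x$ such that
\begin{equation}\label{eq:struct}
(W_\pm f)(x)=f(x)+\int_{\Sph^2}\int_{\R^3}g_\pm(x,dy,\omega)f(S_\omega x-y)\,d\omega,\qquad f\in L^2 .
\end{equation}
In particular, $W_\pm$ and $W_\pm^*$ are bounded on $L^p$ for $1\le p\le\infty$.

Suppose $X$ is a Banach space of measurable functions in which the Schwartz class is dense, on which translations and reflections act isometrically, and on which multiplication by the indicator of any half-space has norm at most $C_X$. Then
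\begin{equation}\label{eq:X}
\|W_\pm f\|_X+\|W_\pm^*f\|_X\le C_X\,C(V)\|f\|_X .
\end{equation}
\end{theorem}

Here convergence in $X$ is understood to imply local convergence in measure. The theorem applies if $|V(x)|\les\la x\ra^{-2}\log^{-1-\delta}(2+|x|)$ with $\delta>0$. It also allows singularities $|x-x_j|^{-2+\delta}$ at several points, and sums $\sum_j s_j^2V_j(s_j(x-x_j))$ with arbitrary scales and centers as long as $\sum_j\|V_j\|_{\dot B^{1/2}}<\infty$.

The bound \eqref{eq:X} comes from a second representation, which uses the whole isometry group $G$ of $\R^3$.

\begin{theorem}\label{thm:group}
Under the same hypotheses on $V$ there are finite complex measures $\nu_\pm$ on the set of pairs $(D,\gamma)$, where $D$ is a half-space or $\R^3$ and $\gamma\in G$, such that
\begin{equation}\label{eq:group}
(W_\pm f)(x)=\int\one_D(x)f(\gamma x)\,d\nu_\pm(D,\gamma).
\end{equation}
Moreover, there is $c(V)>0$ with the following property. If $\tilde V$ is real and $\|V-\tilde V\|_{\cA}\le c(V)$, then zero energy is regular for $H_0+\tilde V$, and the corresponding $\tilde g_\pm$, $\tilde\nu_\pm$ can be chosen so that
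\begin{equation}\label{eq:stab}
\|g_\pm-\tilde g_\pm\|_{L^1_\omega\mes_yL^\infty_x}+\|\nu_\pm-\tilde\nu_\pm\|\le C(V)\|V-\tilde V\|_{\cA}.
\end{equation}
\end{theorem}

The stability estimate of \cite[Theorem 1.2]{BS1} has the additional term $\|(V-\tilde V)/(|V|+|\tilde V|)\|_\infty$ on the right, which \eqref{eq:stab} removes. Two supplementary statements of \cite{BS1} are not claimed here. We give no explicit bound for $C(V)$, and we do not assert that $g_\pm$ depends on $x$ only through $x\cdot\omega$. Formula \eqref{eq:group} takes the place of the latter property.

The next result shows that the threshold in the scale $B^\beta$ is exactly $\beta=\frac12$. It also shows that $\cA$ cannot be replaced by $L^{3/2,1}$ or by the global Kato class, where the dispersive estimate is known \cite{BG}.

\begin{theorem}\label{thm:sharp}
There is a smooth $V\ge0$, of arbitrarily small norm in $L^{3/2,1}$, with $V(x)\le C_\delta\la x\ra^{-2+\delta}$ for every $\delta>0$, such that zero energy is regular and $W_\pm$ are unbounded on $L^1$. In particular, $V\in B^\beta$ for all $\beta<\frac12$ and \eqref{eq:struct} fails.
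\end{theorem}

Counterexamples of other kinds are known for rough potentials in dimensions $n\ge4$ \cite{EGG} and for slowly decaying potentials on the line \cite{HT}.

The proof starts, as in \cite{Yaj,Bec2,BS1}, from Yajima's formula, which expresses the first Born term as an average of reflections cut off to half-spaces. In \cite{BS1} this term is rewritten as an average of translations before it is iterated, and that step costs half a power of decay. We keep the reflections. They commute with $H_0$, and the cutoffs are absorbed by the next factor of $V$, so nothing is lost. Large potentials are then handled by Wiener's theorem, following the strategy of \cite{Bec1,BG,BS1}. This gives \eqref{eq:group}, see Section~\ref{sec:wiener}. In Sections~\ref{sec:refl} and~\ref{sec:born} we pass from products of reflections back to single ones, which gives \eqref{eq:struct}.

\section{Function spaces and spectral theory}\label{sec:spaces}

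We use $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$, $e_\eta(x)=e^{ix\cdot\eta}$, $\tau_af=f(\cdot+a)$, and $U_\gamma f=f\circ\gamma$. The set of oriented planes $\Pi=(r,\omega)$ is $\cP=\R\times\Sph^2$, with measure $d\Pi=dr\,d\omega$. We put
\[
\one_\Pi(x)=\one_{[x\cdot\omega>r]},\qquad S_\Pi x=x-2(x\cdot\omega-r)\omega,\qquad U_\Pi=U_{S_\Pi}.
\]
Fix a radial $\chi\in C_c^\infty(\R^3)$ with $\chi(\eta)=1$ for $|\eta|\le1$ and $\chi(\eta)=0$ for $|\eta|\ge2$. Let $k_\Lambda$ be the approximate identity with $\widehat{k_\Lambda}=\chi(\cdot/\Lambda)$.

\begin{lemma}\label{lem:A}
The space $\cA$ is a Banach space, $\dot B^{1/2}\hookrightarrow\cA\hookrightarrow L^{3/2,1}$, and $\|mV\|_\cA\le\|m\|_\infty\|V\|_\cA$. Both $C_c^\infty$ and $\{F:\hat F\in C_c^\infty(\R^3\setminus0)\}$ are dense in $\cA$.
\end{lemma}

\begin{proof}
An atom on a ball $B$ satisfies
\[
\|F\|_{L^{3/2,1}}=\int_0^{|B|}t^{-1/3}F^*(t)\,dt\les|B|^{1/6}\|F\|_2\les1 .
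\]
Thus atomic series converge in $L^{3/2,1}$, and $\cA$ is complete as a quotient of an $\ell^1$ space. The first embedding follows from $V=\sum_j\one_{A_j}V$, and the multiplier bound is clear. Approximating each atom in $L^2(B)$ shows that $C_c^\infty$ is dense. For $F\in C_c^\infty$ we have $k_\Lambda*F\to F$ in the Schwartz topology as $\Lambda\to\infty$, while $\|k_\delta*F\|_\cA\le\|F\|_1\|k_\delta\|_\cA=C\delta\|F\|_1$. Hence $(k_\Lambda-k_{1/\Lambda})*F\to F$ in $\cA$.
\end{proof}

For real $V\in L^{3/2}$ the operator $H$ is the form sum, with form domain $H^1$. For $\lambda\ge0$ let $R(\lambda)$ be the outgoing free resolvent, with kernel $e^{i\lambda|x-y|}/(4\pi|x-y|)$. Since $|x|^{-1}\in L^{3,\infty}$,
\begin{equation}\label{eq:kato}
\sup_{x,\lambda}|R(\lambda)F(x)|\les\|F\|_{L^{3/2,1}}\les\|F\|_\cA .
\end{equation}
We need one fact from spectral theory. It is \cite[Lemma 3.2]{BS1} and rests on \cite{GS,IJ}.

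\begin{lemma}\label{lem:spec}
If $V\in L^{3/2,1}$ is real-valued and zero energy is regular, then $I+R(\lambda)V$ is invertible on $L^\infty$ for every $\lambda\ge0$.
\end{lemma}

\section{The first Born term and the function $L_F$}\label{sec:first}

This section adapts Yajima's formula and the estimates in \cite[Sections 5, 6]{BS1} to atoms. Set
\[
L_F(r,\omega)=\frac{i}{(2\pi)^3}\int_0^\infty\hat F(s\omega)e^{irs}s\,ds,
\]
understood as a Fourier transform in $s$. To the ball $B$ with center $p$ and radius $\rho$ we attach the probability density
\[
w_B(r,\omega)=\frac1{4\pi^2}\,\frac{\rho}{\rho^2+(r-p\cdot\omega)^2}\qquad\text{on }\cP .
\]

\begin{lemma}\label{lem:L}
If $F$ is an atom on $B$, then
\begin{equation}\label{eq:L2}
\int_\cP|L_F|^2\,w_B^{-1}\,d\Pi\les1 .
\end{equation}
For all $F\in\cA$ one has $\|L_F\|_{L^1(\cP)}\les\|F\|_\cA$.
\end{lemma}

\begin{proof}
Translating $F$ by $p$ shifts $r$ by $p\cdot\omega$, so we may take $p=0$. By Plancherel, $\|L_F\|_2\les\|F\|_2$. Since $s\hat F(s\omega)$ vanishes at $s=0$, Plancherel and Hardy's inequality also give
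\[
\|rL_F\|_2\les\|\nabla\hat F\|_2+\||\xi|^{-1}\hat F\|_2\les\||x|F\|_2\le\rho\|F\|_2 .
\]
This proves \eqref{eq:L2}, and $\|L_F\|_1\les1$ by Cauchy--Schwarz. If $F=\sum c_jF_j$, then $\sum c_j\hat F_j$ converges to $\hat F$ in $L^3$. Hence the $L^1$-convergent series $\sum c_jL_{F_j}$ equals $L_F$.
\end{proof}

For $F\in\cA$ define
\begin{equation}\label{eq:Gamma}
\begin{split}
\Gamma(F)f(x)&=\int_\cP L_F(\Pi)\one_\Pi(x)f(S_\Pi x)\,d\Pi\\
&=\int_{\Sph^2}\int_0^\infty L_F(x\cdot\omega-t,\omega)f(x-2t\omega)\,dt\,d\omega .
\end{split}
\end{equation}
This operator has norm $\les\|F\|_\cA$ on each $L^p$, and $\tau_a\Gamma(F)=\Gamma(\tau_aF)\tau_a$.

\begin{lemma}\label{lem:born1}
Let $F\in\cA$. Then $\Gamma(F)e_\eta(x)=R(|\eta|)(Fe_\eta)(x)$ for all $x,\eta$. Moreover, $\Gamma(F)e^{-itH_0}\to0$ strongly in $L^2$ as $t\to-\infty$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:A}, \ref{lem:L} and \eqref{eq:kato} we may assume $\hat F\in C_c^\infty(\R^3\setminus0)$. For $\xi=s\omega$ and $\eps>0$,
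\[
\frac1{|\xi+\eta|^2-|\eta|^2-i\eps}=\frac is\int_0^\infty e^{-it(s+2\omega\cdot\eta)-\eps t/s}\,dt .
\]
Therefore $(H_0-|\eta|^2-i\eps)^{-1}(Fe_\eta)(x)$ equals
\[
\int_{\Sph^2}\int_0^\infty\Big[\frac i{(2\pi)^3}\int_0^\infty\hat F(s\omega)e^{is(x\cdot\omega-t)}e^{-\eps t/s}s\,ds\Big]e_\eta(x-2t\omega)\,dt\,d\omega .
\]
Two integrations by parts show that the bracket is $O(\la x\cdot\omega-t\ra^{-2})$, uniformly in $\eps$. Letting $\eps\to0$ gives the first assertion.

Let $f$ be a Schwartz function. Integrating the same identity against $(2\pi)^{-3}\hat f(\eta)$ and letting $\eps\to0$, we find
\[
\Gamma(F)f=i\int_{-\infty}^0e^{isH_0}Fe^{-isH_0}f\,ds .
\]
The integrand is $O(\la s\ra^{-3/2})$ in $L^2$. Thus $\|\Gamma(F)e^{-itH_0}f\|_2\le\int_{-\infty}^t\|Fe^{-isH_0}f\|_2\,ds$, which tends to $0$.
\end{proof}

The reflections in $\Gamma(F')$ can be traded for translations without loss, provided the neighboring factor lives at a smaller scale than $F'$.

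\begin{lemma}\label{lem:transl}
Let $F'$ be an atom of radius $\rho'$, and let $F\in L^2$ be supported in a ball $B$ of radius $\rho\le\rho'$. Then each of the operators $F\,\Gamma(F')$ and $\Gamma(F')F$, acting on bounded functions, has the form
\[
\int_{\R^3}F_a\tau_a\,da,\qquad\int_{\R^3}\|F_a\|_2\,da\les\|F\|_2 .
\]
The function $F_a$ is linear in $F'$. It is supported in $B$ in the first case and in $B-a$ in the second.
\end{lemma}

\begin{proof}
Use the second line of \eqref{eq:Gamma}, with polar coordinates $a=-2t\omega$. Relative to $dt\,d\omega$, the coefficient of $\tau_a$ is $F(x)L_{F'}(x\cdot\omega-t,\omega)$ in the first case, and a translate of $F(x)L_{F'}(x\cdot\omega+t,\omega)$ in the second. Let $p$ be the center of $B$, and $B'$ the ball of $F'$. For $x\in B$ we have $w_{B'}(p\cdot\omega+t,\omega)\simeq w_{B'}(x\cdot\omega+t,\omega)$, because $\rho\le\rho'$. By Cauchy--Schwarz and \eqref{eq:L2},
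\begin{align*}
&\Big(\int_{\Sph^2}\int_\R\|F(x)L_{F'}(x\cdot\omega+t,\omega)\|_{L^2_x}\,dt\,d\omega\Big)^2\\
&\qquad\le\int_B|F(x)|^2\int_{\Sph^2}\int_\R\frac{|L_{F'}(x\cdot\omega+t,\omega)|^2}{w_{B'}(p\cdot\omega+t,\omega)}\,dt\,d\omega\,dx\les\|F\|_2^2 .\qedhere
\end{align*}
\end{proof}

\section{The isometry group and Wiener's theorem}\label{sec:wiener}

We solve the Lippmann--Schwinger equation in a space of superpositions of truncated plane waves. Adjoin to $\cP$ an isolated point $\infty$, with $\one_\infty\equiv1$.

\begin{definition}
The space $\cY$ consists of the functions
\begin{equation}\label{eq:Y}
u(x,\eta)=\int\one_\Pi(x)e^{i\eta\cdot\gamma x}\,d\nu(\Pi,\gamma),\qquad x,\eta\in\R^3,
\end{equation}
where $\nu$ is a finite complex Borel measure on $(\cP\cup\{\infty\})\times G$. The norm $\|u\|_\cY$ is the infimum of $\|\nu\|$. We set $\Op(u)=\int\one_\Pi U_\gamma\,d\nu$.
\end{definition}

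Since $|u|\le\|\nu\|$, the space $\cY$ is a quotient of the space of measures by a closed subspace, and so it is complete. For Schwartz $f$,
\begin{equation}\label{eq:Op}
\Op(u)f(x)=(2\pi)^{-3}\int u(x,\eta)\hat f(\eta)\,d\eta .
\end{equation}
Thus $\Op(u)$ depends only on $u$. Its norm on $L^p$ is at most $\|u\|_\cY$. The function $u_0(x,\eta)=e^{ix\cdot\eta}$ lies in $\cY$, and $\Op(u_0)=I$.

Let $\widehat\mes$ be the algebra of Fourier transforms of finite measures, viewed as functions of $\eta$. Composing $\gamma$ with translations shows that $\cY$ is a Banach module over $\widehat\mes$. Also, $\int u(x,\cdot)\psi(x)\,dx\in\widehat\mes$ for $u\in\cY$ and $\psi\in L^1$.

For a function $b(x,\eta)$ write $(\cR b)(\cdot,\eta)=R(|\eta|)b(\cdot,\eta)$. The following lemma is what allows us to iterate at the critical scaling.

\begin{lemma}\label{lem:key}
Let $b(x,\eta)=\int F_\alpha(x)e^{i\eta\cdot\gamma_\alpha x}\,d\mu(\alpha)$, where $\mu$ is $\sigma$-finite, $\alpha\mapsto(F_\alpha,\gamma_\alpha)\in\cA\times G$ is measurable, and $\int\|F_\alpha\|_\cA\,d\mu<\infty$. Then $\cR b\in\cY$ and
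\[
\|\cR b\|_\cY\les\int\|F_\alpha\|_\cA\,d\mu,\qquad Z:=\Op(\cR b)=\int\Gamma(F_\alpha)U_{\gamma_\alpha}\,d\mu .
\]
Moreover, $Ze^{-itH_0}\to0$ strongly as $t\to-\infty$. For Schwartz $f$ one has, in the sense of distributions,
\begin{equation}\label{eq:comm}
H_0Zf-ZH_0f=\int F_\alpha U_{\gamma_\alpha}f\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
The function $e_\eta\circ\gamma$ is a constant multiple of $e_{\eta'}$ with $|\eta'|=|\eta|$. Lemma~\ref{lem:born1} therefore gives
\[
(\cR b)(x,\eta)=\iint L_{F_\alpha}(\Pi)\one_\Pi(x)e^{i\eta\cdot\gamma_\alpha S_\Pi x}\,d\Pi\,d\mu(\alpha).
\]
This has the form \eqref{eq:Y}, and Lemma~\ref{lem:L} bounds its norm. The strong limit follows from Lemma~\ref{lem:born1} and dominated convergence, since $U_\gamma$ commutes with $H_0$. Finally, \eqref{eq:comm} follows from \eqref{eq:Op} and $(-\Delta_x-|\eta|^2)\cR b=b$.
\end{proof}

Define $T_Vu=\cR(Vu)$. Since $\|V\one_\Pi\|_\cA\le\|V\|_\cA$, the lemma yields
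\begin{equation}\label{eq:TV}
\|T_V\|_{\cY\to\cY}\les\|V\|_\cA .
\end{equation}
The operator $T_V$ commutes with multiplication by $\widehat\mes$. To invert $I+T_V$ for large $V$, we treat high and bounded energies separately.

\begin{lemma}\label{lem:high}
Let $V\in\cA$ and $m_\Lambda(\eta)=1-\chi(\eta/\Lambda)$. Then $\|m_\Lambda T_V^2\|_{\cY\to\cY}\to0$ as $\Lambda\to\infty$.
\end{lemma}

\begin{proof}
The $m_\Lambda$ are bounded in $\widehat\mes$. By \eqref{eq:TV} we may therefore assume $V\in C_c^\infty(B)$ for a ball $B$. By Lemma~\ref{lem:transl}, $V\Gamma(F)=\int K_F(a)\tau_a\,da$, where $F\mapsto K_F$ is bounded and linear from $L^2(B)$ to $L^1(\R^3_a;L^2(B))$. Put $K_F^\Lambda=K_F-k_\Lambda*_aK_F$. Then
\[
m_\Lambda(\eta)V\Gamma(F)e_\eta=\int K_F^\Lambda(a)\,\tau_ae_\eta\,da .
\]
As $m_\Lambda$ is radial, this remains true with $U_\gamma e_\eta$ in place of $e_\eta$. For $u$ as in \eqref{eq:Y} we obtain
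\[
(m_\Lambda VT_Vu)(\cdot,\eta)=\iint K^\Lambda_{V\one_\Pi}(a)\,\tau_aU_\gamma e_\eta\,da\,d\nu(\Pi,\gamma).
\]
By Lemma~\ref{lem:key}, $\|m_\Lambda T_V^2\|\le C_B\sup_\Pi\|K^\Lambda_{V\one_\Pi}\|_{L^1_aL^2_x}$.

The set of all $V\one_\Pi$ is compact in $L^2(B)$, since $V\one_\Pi$ is continuous in $\Pi$ and equals $0$ or $V$ for large $|r|$. An approximate identity converges uniformly on compact subsets of $L^1_aL^2_x$. Hence the supremum tends to $0$.
\end{proof}

\begin{lemma}\label{lem:low}
Let $V\in\cA$ and $\zeta\in C_c^\infty(\R^3_\eta)$. There are $v_1,\dots,v_N\in\cY$, $\psi_1,\dots,\psi_N\in L^1$, and an operator $Q$ on $\cY$ with $\|Q\|\le\frac12$, such that
\begin{equation}\label{eq:finite}
\zeta T_Vu=Qu+\sum_{j=1}^N\ell_j(u)v_j,\qquad \ell_j(u)(\eta)=\zeta(\eta)\int u(x,\eta)\psi_j(x)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:TV} it suffices to achieve $\|Q\|\le\frac14$ for $V\in C_c^\infty(B)$. Let $\cH=L^2(B;H^2(\R^3_\eta))$. Each $b\in\cH$ can be written as
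\[
b(x,\eta)=\int k(x,y)e^{i\eta\cdot y}\,dy=\int k(x,x+a)e^{i\eta\cdot(x+a)}\,da ,
\]
and by Cauchy--Schwarz
\begin{equation}\label{eq:H}
\int\|k(x,x+a)\|_{L^2_x(B)}\,da\les\|\la a\ra^2k(x,x+a)\|_{L^2_{x,a}}\le C_B\|b\|_\cH .
\end{equation}
In particular, $\cR b\in\cY$.

Writing $\gamma x=Ax+c$ with $A\in O(3)$, we have
\[
\zeta Vu=\int e^{i\eta\cdot c}\,b_{\Pi,A}\,d\nu,\qquad b_{\Pi,A}(x,\eta)=\zeta(\eta)V(x)\one_\Pi(x)e^{i\eta\cdot Ax}.
\]
The functions $b_{\Pi,A}$ form a compact subset of $\cH$. Let $(\phi_j)$ be an orthonormal basis of $L^2(B)$, and let $E_N$ be the orthogonal projection, in the variable $x$, onto the span of $\phi_1,\dots,\phi_N$. Put $Qu=\cR(I-E_N)(\zeta Vu)$. By \eqref{eq:H} and Lemma~\ref{lem:key},
\[
\|Q\|\le C_B\sup_{\Pi,A}\|(I-E_N)b_{\Pi,A}\|_\cH\to0\qquad(N\to\infty).
\]
Choose $\tilde\zeta\in C_c^\infty$ with $\tilde\zeta\zeta=\zeta$. Then \eqref{eq:finite} holds with $v_j=\cR(\tilde\zeta(\eta)\phi_j(x))$ and $\psi_j=V\bar\phi_j$.
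\end{proof}

We use Wiener's theorem in its classical local form: if $d\in\widehat{L^1}$ has no zero on a compact set, then $dd'=1$ on that set for some $d'\in\widehat{L^1}$.

\begin{prop}\label{prop:inv}
Let $V\in\cA$ be real and let zero energy be regular. Then $I+T_V$ has a bounded inverse on $\cY$.
\end{prop}

\begin{proof}
Write $T=T_V$. If $u=-Tu$, then $u(\cdot,\eta)=0$ a.e.\ for each $\eta$ by Lemma~\ref{lem:spec}, whence $u=-Tu=0$ everywhere. By the open mapping theorem it remains to solve $(I+T)u=h$ for a given $h\in\cY$.

Choose $\Lambda$ with $\|m_\Lambda T^2\|<1$, and let $\chi_0=\chi(\cdot/2\Lambda)$. Since $m_\Lambda=1$ on the support of $1-\chi_0$, the function
\[
u'=(1-\chi_0)(I-T)(I-m_\Lambda T^2)^{-1}h\in\cY
\]
satisfies $(I+T)u'=(1-\chi_0)h$.

Next, apply Lemma~\ref{lem:low} with $\zeta=1$ on $\supp\chi_0$. Set
\[
z_0=(I+Q)^{-1}h,\qquad z_k=(I+Q)^{-1}v_k,\qquad M_{jk}=\delta_{jk}+\ell_j(z_k)\quad(1\le j,k\le N).
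\]
Then
\begin{equation}\label{eq:M}
(I+\zeta T)z_0=h+\sum_j\ell_j(z_0)v_j,\qquad(I+\zeta T)z_k=\sum_jM_{jk}v_j .
\end{equation}
Suppose $\eta\in\supp\chi_0$ and $M(\eta)c=0$. By \eqref{eq:M}, the bounded function $z=\sum_{k\ge1}c_kz_k(\cdot,\eta)$ is annihilated by $I+R(|\eta|)V$. So $z=0$, and $0=(M(\eta)c)_j=c_j+\int z\psi_j=c_j$. Thus $\det M\ne0$ on $\supp\chi_0$.

The entries of $M-I$ lie in $\zeta\,\widehat\mes\subset\widehat{L^1}$. Wiener's theorem for $\zeta\det M$ and Cramer's rule show that $\chi_0M^{-1}$ has entries in $\widehat{L^1}$. Hence
\[
u''=\chi_0z_0-\sum_{j,k=1}^N(\chi_0M^{-1})_{kj}\,\ell_j(z_0)\,z_k\in\cY .
\]
We have $\zeta u''=u''$, and \eqref{eq:M} gives $(I+T)u''=\chi_0h$. Take $u=u'+u''$.
\end{proof}

\begin{prop}\label{prop:W}
Under the same hypotheses, let $u_V=(I+T_V)^{-1}u_0$. Then $W_-=\Op(u_V)$.
\end{prop}

\begin{proof}
Let $\Omega=\Op(u_V)$, so that $I-\Omega=\Op(T_Vu_V)$. For Schwartz $f$, \eqref{eq:comm} gives $(-\Delta+V)\Omega f=\Omega H_0f$ in distributions. Since $\Omega f\in L^2\cap L^6$, we have $V\Omega f\in L^{6/5}\subset H^{-1}$, and so $\Omega f\in H^1$. Therefore $\Omega f$ lies in the domain of $H$, and $H\Omega f=\Omega H_0f$. It follows that $e^{itH}\Omega e^{-itH_0}=\Omega$. By Lemma~\ref{lem:key},
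\[
e^{itH}e^{-itH_0}-\Omega=e^{itH}\Op(T_Vu_V)e^{-itH_0}\to0
\]
strongly as $t\to-\infty$.
\end{proof}

\section{Estimating products of reflections}\label{sec:refl}

The maps $x\mapsto S_\omega x-y$ form a null set in $G$, so \eqref{eq:struct} does not follow formally from \eqref{eq:group}. However, the coefficient in \eqref{eq:struct} may depend on $x$. It is therefore enough to majorize the kernel of $W_--I$.

\begin{definition}\label{def:star}
For an operator $K$, let $\|K\|_*$ be the infimum of the masses of those positive measures $\mu$ on $\Sph^2\times\R^3$ whose first marginal is absolutely continuous and for which
\begin{equation}\label{eq:star}
|Kf(x)|\le\int|f(S_\omega x-y)|\,d\mu(\omega,y)\quad\text{a.e., for each } f\in C_c(\R^3).
\end{equation}
We say that a positive operator $M$ \emph{majorizes} $K$ if $|Kf|\le M|f|$.
\end{definition}

The quantity $\|K\|_*$ is countably subadditive and monotone under majorization. It does not change if $K$ is composed with a translation on either side, or conjugated by an isometry or a dilation. Consequently
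\begin{equation}\label{eq:conj}
\|U_\gamma KU_{\gamma'}\|_*=\|U_AK\|_*,\qquad A=\text{the linear part of }\gamma\gamma' .
\end{equation}
All majorizing measures below are given by explicit formulas which are measurable in the parameters (planes, balls, atoms, isometries). We may therefore integrate the resulting bounds over these parameters.

For a ball $B$ consider the average $P_B=\int w_B(\Pi)U_\Pi\,d\Pi$. We decompose it according to how far the reflection moves the point $x$.

\begin{lemma}\label{lem:P}
For each $B$ there are Borel functions $\theta_k(x,\Pi)\ge0$, $k\ge0$, with $\sum_k\theta_k=1$ whenever $S_\Pi x\ne x$, such that the operators
\[
P_B^kf(x)=\int\theta_k(x,\Pi)w_B(\Pi)f(S_\Pi x)\,d\Pi,\qquad P_B^{\le k}=\sum_{j\le k}P_B^j,
\]
have the following properties, with absolute constants.
\begin{enumerate}
\item[(i)] $P_B^k$ is majorized by $\int U_\gamma\,d\mu_k(\gamma)$, where $\mu_k$ is a positive measure of mass $\les2^{-k}$ on the orientation preserving isometries.
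\item[(ii)] Let $A$ be the linear part of $\gamma\gamma'$. Then
\[
\|U_\gamma P_B^{\le k}U_{\gamma'}\|_*\les\begin{cases}2^k&\text{for every }A,\\ k+1&\text{if }\det A=1.\end{cases}
\]
If $A$ is the reflection in a plane, then $\|U_\gamma P_BU_{\gamma'}\|_*\les1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Being a decreasing function of $|r-p\cdot\omega|$, the density $w_B$ is an average over $\sigma>0$ of the probability densities $(8\pi\sigma)^{-1}\one_{[|r-p\cdot\omega|\le\sigma]}$. It suffices to prove the lemma for each of these and to average the decompositions. After a translation and a dilation, $p=0$ and $\sigma=1$.

If $y=S_\Pi x\ne x$, then $\pm\Pi$ are the two orientations of the plane bisecting $x$ and $y$, and
\begin{equation}\label{eq:bisect}
x-y=\pm|x-y|\,\omega,\qquad\big||x|^2-|y|^2\big|=2|r|\,|x-y| .
\end{equation}
If $\Phi(-r,-\omega)=\Phi(r,\omega)$, polar coordinates about $x$ show that $\int\Phi(\Pi)U_\Pi\,d\Pi$ has the kernel $\Phi(\Pi)|x-y|^{-2}$, with $\Pi$ the bisecting plane. Our average thus has the kernel
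\[
P(x,y)=\frac1{8\pi|x-y|^2}\,\one_{[\,||x|^2-|y|^2|\le2|x-y|\,]} .
\]
Let $P^k$ be its restriction to the set where
\[
2^{-k-1}\le\frac{|x-y|}{1+|x|+|y|}<2^{-k}.
\]

(i) Put $\delta=2^{-k}$ and $m=\max(1,|x|)$, and suppose $P^k(x,y)\ne0$, $y\ne0$. Then
\[
\big||x|-|y|\big|(1+|x|+|y|)\le3|x-y|,
\]
so $||x|-|y||\le3\delta$. Hence $\frac12\delta m\le|x-y|\le6\delta m$, and $P^k(x,y)\les(\delta m)^{-2}$.

There is $A_0\in SO(3)$ with $\|A_0-I\|\le9\delta$ and $|A_0x-y|\le6\delta$. Indeed, take $A_0=I$ if $|x|\le1$, and otherwise the smallest rotation which sends $x$ to $|x|y/|y|$. The rotations $A'$ with $\|A'-I\|\le\delta$ and $|A'x-x|\le\delta$ have Haar measure $\gtrsim\delta(\delta/m)^2$. For each of them, $A=A_0A'$ satisfies $\|A-I\|\le10\delta$ and $|Ax-y|\le7\delta$.

Now put the measure
\[
\delta^{-5}\,\one_{[\|A-I\|\le10\delta]}\one_{[|c|\le7\delta]}\,dA\,dc
\]
on the maps $x\mapsto Ax+c$, $A\in SO(3)$. Its mass is $\les\delta$. By the preceding paragraph, the kernel of the associated operator at $(x,y)$ is $\gtrsim\delta^{-5}\delta^3m^{-2}=(\delta m)^{-2}$. This proves (i).

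(ii) By \eqref{eq:conj} it suffices to consider the kernel $P^{\le k}(Ax,y)$. On its support write $y=S_\Pi x$ and $q=|Ax-y|/|x-y|$. Let $\pi_A$ be the orthogonal projection onto $\ker(A-I)$. We claim that
\[
q\ge|r|,\qquad q\ge2^{-k-1},\qquad q\ge|\pi_A\omega| .
\]
The first bound follows from \eqref{eq:bisect} and $||x|^2-|y|^2|\le2|Ax-y|$. The second follows from $|x-y|\le1+|Ax|+|y|$. The third follows from $\pi_A(Ax-y)=\pi_A(x-y)$.

Since $P^{\le k}(Ax,y)\le q^{-2}|x-y|^{-2}$, the operator $U_AP^{\le k}$ is majorized by $\int\Phi(\Pi)U_\Pi\,d\Pi$ with
\[
\Phi=\max(|r|,2^{-k-1},|\pi_A\omega|)^{-2},\qquad\int_\cP\Phi\,d\Pi=\int_{\Sph^2}\frac{4\,d\omega}{\max(2^{-k-1},|\pi_A\omega|)} .
\]
This majorant is admissible in \eqref{eq:star}, as $S_\Pi x=S_\omega x+2r\omega$. The integral is always $\les2^k$. If $\det A=1$, then $\pi_A$ has rank at least one and the integral is $\les k+1$. If $A$ is a reflection, then $\pi_A$ has rank two and $|\pi_A\omega|^{-1}$ is integrable, so the argument applies with $k=\infty$.
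\end{proof}

\begin{cor}\label{cor:P}
Let $B_1,B_2,B_3$ be any balls and $\gamma_0,\dots,\gamma_3\in G$. Then
\begin{equation}\label{eq:three}
\|U_{\gamma_0}P_{B_1}^{k_1}U_{\gamma_1}P_{B_2}^{k_2}U_{\gamma_2}P_{B_3}^{k_3}U_{\gamma_3}\|_*\les2^{-(k_1+k_2+k_3)/3}.
\end{equation}
If $\gamma_0\gamma_1\gamma_2$ preserves orientation, then
\begin{equation}\label{eq:two}
\|U_{\gamma_0}P_{B_1}U_{\gamma_1}P_{B_2}U_{\gamma_2}\|_*\les1 .
\end{equation}
\end{cor}

\begin{proof}
For \eqref{eq:three}, keep a factor with the smallest $k_i$, majorize the other two by (i), and apply (ii). The result is $\les2^{2\min k_i-\sum k_i}\le2^{-\sum k_i/3}$. For \eqref{eq:two}, decompose both averages and argue in the same way. The isometries in (i) preserve orientation, so we obtain $\sum_{k_1,k_2}(1+\min k_i)2^{-\max k_i}<\infty$.
\end{proof}

The densities $L_F/w_B$ need not be bounded. Their square integrability is enough to reduce matters to the averages $P_B$.

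\begin{prop}\label{prop:prod}
For $n\ge1$ and any atoms $F_1,\dots,F_n$ one has $\|\Gamma(F_1)\cdots\Gamma(F_n)\|_*\le C_n$.
\end{prop}

\begin{proof}
Let $B_i$ be the ball of $F_i$. Put $dw_i=w_{B_i}(\Pi_i)\,d\Pi_i$ and $h_i=|L_{F_i}(\Pi_i)|/w_{B_i}(\Pi_i)$. By \eqref{eq:L2}, $\int(h_i+h_i^2)\,dw_i\les1$. The product is majorized by
\begin{equation}\label{eq:prod}
f\mapsto\int h_1\cdots h_n\,f(x_n)\,dw_1\cdots dw_n,\qquad x_0=x,\quad x_i=S_{\Pi_i}x_{i-1}.
\end{equation}
We shall bound $h_1\cdots h_n$ by functions which are independent of some of the $\Pi_i$. Integration in these variables produces factors $P_{B_i}$. We estimate the result with the other planes fixed, and integrate over those planes last.

The case $n=1$ is immediate. For $n=2$ use $h_1h_2\le h_1^2+h_2^2$ and the last assertion of Lemma~\ref{lem:P}. For even $n\ge4$ use $h_1h_2h_3h_4\le(h_1h_2)^2+(h_3h_4)^2$. Each term has two averages and an even number of fixed reflections, so \eqref{eq:two} applies.

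Let $n\ge3$ be odd. Split the domain of integration according to the least integer $j\ge0$ with $\max(h_1,h_2,h_3)\le2^j$, and according to the first index $l\le3$ at which $\min(h_1,h_2,h_3)$ is attained. On each piece insert into \eqref{eq:prod} the partition $1=\sum_k\theta_k(x_{l-1},\Pi_l)$ belonging to $B_l$.

For the terms with $k\ge12j$ use $h_1h_2h_3\le2^{3j}$, and then extend the integration to all planes. Summing \eqref{eq:three} over $k_l\ge12j$ and over the other two indices, we find that these terms contribute $\le C_n2^{3j}2^{-4j}$.

Terms with $k<12j$ occur only if $j\ge1$. Then the maximum exceeds $2^{j-1}$, whence
\[
h_1h_2h_3\le2^{1-j}\prod_{i\le3,\ i\ne l}h_i^2 .
\]
Extend the integration to all planes again. We obtain one factor $P_{B_l}^{\le12j-1}$ and $n-1$ fixed reflections. Since $n-1$ is even, Lemma~\ref{lem:P}(ii) bounds this contribution by $C_nj2^{-j}$. Both bounds are summable in $j$.
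\end{proof}

\section{The higher order terms in the Born series}\label{sec:born}

Iterating Lemma~\ref{lem:key}, we find for $u$ as in \eqref{eq:Y} that
\begin{multline}\label{eq:iter}
\Op(T_{F_1}\cdots T_{F_n}u)\\=\int\prod_{i=1}^nL_{F_i\one_{\Pi_{i+1}}}(\Pi_i)\;\one_{\Pi_1}U_{\Pi_1}\cdots U_{\Pi_n}U_\gamma\,d\Pi_1\cdots d\Pi_n\,d\nu(\Pi_{n+1},\gamma).
\end{multline}
In contrast to \eqref{eq:prod}, consecutive planes are now coupled. In a long product this does no harm.

\begin{prop}\label{prop:seven}
For $F_1,\dots,F_7\in\cA$ and $u\in\cY$,
\[
\|\Op(T_{F_1}\cdots T_{F_7}u)\|_*\les\|u\|_\cY\prod_{i=1}^7\|F_i\|_\cA .
\]
\end{prop}

\begin{proof}
By \eqref{eq:TV} and countable subadditivity we may assume that $F_i$ is an atom on a ball $B_i$. Then so is $F_i\one_{\Pi_{i+1}}$. Hence
\[
h_i(\Pi_i,\Pi_{i+1})=|L_{F_i\one_{\Pi_{i+1}}}(\Pi_i)|/w_{B_i}(\Pi_i)
\]
satisfies $\int h_i^2\,dw_i\les1$ uniformly in $\Pi_{i+1}$, with $dw_i$ as before. In \eqref{eq:iter} use
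\[
h_1\cdots h_7\le(h_1h_2h_3)^2+(h_4h_5h_6h_7)^2 .
\]
The first term is independent of $\Pi_5,\Pi_6,\Pi_7$, and the second of $\Pi_1,\Pi_2,\Pi_3$. In either case, integration in these three variables gives three averages $P_{B_i}$. By \eqref{eq:three}, summed over $k_1,k_2,k_3$, the resulting operator has $\|\cdot\|_*\les1$ uniformly in all remaining variables. Now integrate over the other planes in increasing order of the index, and finally against $|\nu|$.
\end{proof}

It remains to treat the short products. Set
\[
J(F_1,\dots,F_n)=\Op(T_{F_1}\cdots T_{F_n}u_0).
\]
We decouple the planes by reorganizing $J$ around the atom of smallest radius, so that Lemma~\ref{lem:transl} applies. The algebra behind this is the Leibniz rule for $[H_0,\cdot]$, or equivalently Baxter's identity \cite{Bax} for Friedrichs' operation $\Gamma$ \cite{Fri}. A similar reordering of iterated integrals by scale is used in rough path theory \cite{Unt}.

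\begin{prop}\label{prop:J}
For each $n\ge1$ one has $\|J(F_1,\dots,F_n)\|_*\le C_n\prod_i\|F_i\|_\cA$.
\end{prop}

\begin{proof}
Again we may assume that the $F_i$ are atoms. For $\rho>0$ let $\cE_\rho$ be the class of operators $H^2\to L^2$ of the form
\[
E=\int F_\alpha\tau_{a_\alpha}\,d\mu(\alpha),\qquad F_\alpha\text{ atoms of radius }\rho .
\]
Let $\cG_\rho$ be the class of finite sums of operators
\[
\int\Gamma(F_{1,\alpha})\cdots\Gamma(F_{k,\alpha})\tau_{a_\alpha}\,d\mu(\alpha),\qquad k\ge1,\quad F_{i,\alpha}\text{ atoms of radii}\ge\rho .
\]
In both cases $\mu$ is a finite complex measure. We call the sum of the total variations the \emph{size} of the representation, and the largest $k$ its \emph{length}.

Translations can be moved to the right, so $\cG_\rho$ is closed under products. By Lemma~\ref{lem:transl},
\begin{equation}\label{eq:module}
\cG_\rho\,\cE_\rho\subset\cE_\rho,\qquad\cE_\rho\,\cG_\rho\subset\cE_\rho .
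\end{equation}
Sizes multiply under these operations, up to a constant depending only on the length. For $E\in\cE_\rho$ put $\Gamma(E)=\int\Gamma(F_\alpha)\tau_{a_\alpha}\,d\mu\in\cG_\rho$.

By Proposition~\ref{prop:prod} it suffices to prove the following claim: \emph{if $\rho$ is the smallest radius among $F_1,\dots,F_n$, then $J(F_1,\dots,F_n)\in\cG_\rho$, with length at most $n$ and size at most $C_n$.}

Let $\cN$ be the algebra of operators $Z$, bounded on $L^2$ and on $H^2$, such that $Ze^{-itH_0}\to0$ strongly in $L^2$ as $t\to-\infty$. An element of $\cN$ is determined by its commutator with $H_0$. Indeed, if the commutator vanishes, then $\|Zf\|_2=\|Ze^{-itH_0}f\|_2\to0$. Write $J_{k,l}=J(F_k,\dots,F_l)$ for $k\le l$, and $J_{k,k-1}=I$. Since atoms lie in $L^2$ and $H^2\subset L^\infty$, Lemma~\ref{lem:key} shows that $J_{k,l}$ for $k\le l$ and $\Gamma(E)$ for $E\in\cE_\rho$ belong to $\cN$, with
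\begin{equation}\label{eq:comm2}
[H_0,J_{k,l}]=F_kJ_{k+1,l},\qquad[H_0,\Gamma(E)]=E .
\end{equation}

We prove the claim by induction on $n$. It is clear for $n=1$. For $n\ge2$ let $F_m$ have radius $\rho$, and define
\[
E_m=F_mJ_{m+1,n},\qquad E_k=-\sum_{l=k+1}^mJ_{k,l-1}E_l\quad(k=m-1,\dots,1).
\]
Each $J$ appearing here involves fewer than $n$ atoms, all of radius $\ge\rho$. So it equals $I$ or lies in $\cG_\rho$. By \eqref{eq:module}, all $E_k$ lie in $\cE_\rho$ and have size $\le C_n$. We assert that
\begin{equation}\label{eq:reorder}
J_{k,n}=\sum_{l=k}^mJ_{k,l-1}\Gamma(E_l),\qquad1\le k\le m .
\end{equation}
Both sides are in $\cN$, so it suffices to compare commutators. For $k=m$ they agree by \eqref{eq:comm2}. If $k<m$ and \eqref{eq:reorder} holds for $k+1$, then the commutator of $H_0$ with the right-hand side is
\[
F_k\sum_{l=k+1}^mJ_{k+1,l-1}\Gamma(E_l)+\sum_{l=k}^mJ_{k,l-1}E_l=F_kJ_{k+1,n}+0=[H_0,J_{k,n}].
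\]
This proves \eqref{eq:reorder}. The case $k=1$ and the induction hypothesis give the claim.
\end{proof}

\section{The proofs of Theorems~\ref{thm:main} and~\ref{thm:group}}\label{sec:proof}

Since $V$ is real, $W_+f=\overline{W_-\bar f}$. It is therefore enough to consider $W_-$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:W} and the equation $u_V=u_0-T_Vu_V$,
\begin{equation}\label{eq:expand}
W_--I=\sum_{n=1}^6(-1)^n\Op(T_V^nu_0)-\Op(T_V^7u_V).
\end{equation}
Propositions~\ref{prop:seven} and~\ref{prop:J} give $\|W_--I\|_*<\infty$. Let $\mu$ be a finite measure as in \eqref{eq:star}, and disintegrate it as $\mu_\omega(dy)\,d\omega$. Let $M(x,dz)$ be the image of $\mu$ under $(\omega,y)\mapsto S_\omega x-y$.

Since $W_--I=\Op(u_V-u_0)$, this operator is given by a Borel family of complex measures $K(x,dz)$. Testing \eqref{eq:star} on a countable uniformly dense subset of $C_c$, we get $|K(x,\cdot)|\le M(x,\cdot)$ for a.e.\ $x$. Thus $K(x,dz)=m(x,z)M(x,dz)$ with $|m|\le1$. We can take $m$ jointly Borel by defining it as the limit of the ratios of the two measures on the dyadic cubes containing $z$. Then
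\[
g_-(x,dy,\omega)=m(x,S_\omega x-y)\,\mu_\omega(dy)
\]
satisfies \eqref{eq:struct} for $f\in C_c$. Both sides are bounded on $L^2$, so \eqref{eq:struct} holds for all $f\in L^2$.

Next, $W_-=\int\one_\Pi U_\gamma\,d\nu$ and $W_-^*=\int U_{\gamma^{-1}}\one_\Pi\,d\bar\nu$, where $\nu$ represents $u_V$. This gives the $L^p$ bounds. Every isometry is a product of reflections, so $\|\one_\Pi U_\gamma f\|_X\le C_X\|f\|_X$. The space $X$ is separable, because the dense inclusion of the Schwartz space is continuous by the closed graph theorem. For Schwartz $f$, the map $(\Pi,\gamma)\mapsto\one_\Pi U_\gamma f$ is continuous into $L^2$, and hence Borel into the separable Banach space $X\cap L^2$. It is thus Bochner integrable there, and $\|W_-f\|_X\le C_X\|\nu\|\|f\|_X$. The same argument applies to $W_-^*$, and \eqref{eq:X} follows by density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
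Formula \eqref{eq:group} is Proposition~\ref{prop:W}. Let $\|V-\tilde V\|_\cA$ be small. By \eqref{eq:kato} and Lemma~\ref{lem:spec}, $I+R(0)\tilde V$ is invertible on $L^\infty$, so zero energy is regular for $H_0+\tilde V$. By \eqref{eq:TV}, Proposition~\ref{prop:inv} and a Neumann series,
\[
\|u_V-u_{\tilde V}\|_\cY\le C(V)\|V-\tilde V\|_\cA .
\]
Subtract the expansions \eqref{eq:expand} for $V$ and $\tilde V$. The multilinear bounds of Section~\ref{sec:born} then give $\|\tilde W_--W_-\|_*\le C(V)\|V-\tilde V\|_\cA$. So $\tilde W_--W_-$ has a representing measure and, by the preceding proof, a structure function, both of norm $\le C(V)\|V-\tilde V\|_\cA$. Adding these to $\nu_-$ and $g_-$ yields \eqref{eq:stab}.
\end{proof}

\section{The proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

In this section all potentials are real and satisfy $\|V\|_{L^{3/2,1}}<\eps_0$, where $\eps_0>0$ is any sufficiently small number. Then $\|R(\lambda)V\|_{\infty\to\infty}\le\frac1{10}$ by \eqref{eq:kato}, so zero energy is regular. We also use the standard fact that $W_-(V)$ exists and is given by its Born series, whose $n$th term is an $n$-linear map from $L^{3/2}$ to the bounded operators on $L^2$, of norm at most $C^n$. This goes back to Kato \cite{Kat}, and also follows from the endpoint Strichartz estimates \cite{KT}.

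Thus $W_-(V)$ depends continuously on $V\in L^{3/2,1}$ in the operator norm of $L^2$. By Fatou's lemma,
\[
N(V)=\sup\{\|W_-(V)f\|_1: f\text{ Schwartz},\ \|f\|_1\le1\}\in[0,\infty]
\]
is lower semicontinuous. It is invariant under $V\mapsto V_s=s^2V(s\,\cdot)$.

The example rests on the following observation. For $n$ distant bumps of height $\delta$ the Lorentz norm is of size $\delta n^{2/3}$, whereas the waves they scatter have total $L^1$ norm $\gtrsim\delta n$.

\begin{lemma}\label{lem:bumps}
For all $\eps,M>0$ there is $0\le F\in C_c^\infty(\R^3\setminus0)$ with $\|F\|_{L^{3/2,1}}<\eps$ and $N(F)>M$.
\end{lemma}

\begin{proof}
Fix nonnegative $\phi\in C_c^\infty(\{|x|<1\})$ and $\psi\in C_c^\infty((0,\frac1{10}))$, each of integral one. Let $f_\lambda(x)=\sin(\lambda|x|)/|x|$. Then $f=\int\psi(\lambda)f_\lambda\,d\lambda$ is a Schwartz function. Choose distinct unit vectors $\omega_1,\dots,\omega_n$ and set
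\[
F=\delta\sum_{j=1}^n\phi(\cdot-D\omega_j),\qquad\delta=n^{-5/6}.
\]
For large $D$ the supports are disjoint and $\|F\|_{L^{3/2,1}}=n^{-1/6}\|\phi\|_{L^{3/2,1}}$. We fix a large $n$ and let $D\to\infty$. Since $f_\lambda$ is a superposition of the $e_\eta$ with $|\eta|=\lambda$, Proposition~\ref{prop:W} gives
\begin{equation}\label{eq:Wf}
W_-f=f-\int\psi(\lambda)R(\lambda)Fv_\lambda\,d\lambda,\qquad v_\lambda=(I+R(\lambda)F)^{-1}f_\lambda .
\end{equation}

On $\supp F$ we have $f_\lambda=O(D^{-1})$, and hence $v_\lambda=O(D^{-1})$. In the equation for $v_\lambda$ on one bump, the other bumps therefore contribute $O(D^{-2})$. Moreover, $Df_\lambda(D\omega_k+z)=\sin(\lambda(D+\omega_k\cdot z))+O(D^{-1})$ for $|z|\le1$. Inverting $I+R(\lambda)\delta\phi$ on the unit ball, we obtain, uniformly in $\lambda\in\supp\psi$ and $|z|\le1$,
\begin{equation}\label{eq:local}
Dv_\lambda(D\omega_k+z)=\frac1{2i}\sum_\pm\pm e^{\pm i\lambda D}u_{\delta\phi}(z,\pm\lambda\omega_k)+O(D^{-1}).
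\end{equation}
Here $|u_{\delta\phi}-u_0|\le\frac19$.

Now let $x=D\omega_j+(D+t)\sigma$ with $0\le t\le1$ and $\sigma\in\Sph^2$. These points fill a shell $\Sigma_j$. Put $d_k=|\omega_j+\sigma-\omega_k|$, so that $d_j=1$. For a.e.\ $\sigma$ we have $\sigma\ne-\omega_j$ and $d_k\notin\{0,1\}$ for all $k\ne j$. Fix such a $\sigma$. Then $D^2f(x)\to0$, and $x$ lies in no other shell once $D$ is large. With $\sigma_k=(\omega_j+\sigma-\omega_k)/d_k$,
\[
|x-D\omega_k-z|=Dd_k+\sigma_k\cdot(t\sigma-z)+O(D^{-1}).
\]
By \eqref{eq:Wf} and \eqref{eq:local}, $D^2W_-f(x)$ is, up to $o(1)$, a sum of integrals $\int e^{i\lambda D(d_k\pm1)}a_{k,\pm}(\lambda)\,d\lambda$, where $a_{k,\pm}\in L^1$ does not depend on $D$. By the Riemann--Lebesgue lemma only the term with $k=j$ and the minus sign survives. Hence
\[
D^2|W_-f(x)|\to\frac\delta{8\pi}\Big|\iint\psi(\lambda)\phi(z)e^{i\lambda(t-\sigma\cdot z)}u_{\delta\phi}(z,-\lambda\omega_j)\,dz\,d\lambda\Big|\ge\frac\delta{16\pi},
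\]
since the factor multiplying $\psi\phi$ differs from $1$ by at most $\frac3{10}+\frac19$.

Fatou's lemma in $(t,\sigma)$, applied on the disjoint sets $\Sigma_j\setminus\bigcup_{k\ne j}\Sigma_k$, yields $\liminf_{D\to\infty}\|W_-f\|_1\ge n\delta/4=n^{1/6}/4$. As $f$ is independent of $n$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:scales}
If $V,F\in C_c^\infty$ and $\|V\|_{L^{3/2,1}}+\|F\|_{L^{3/2,1}}<\eps_0$, then $\liminf_{s\to0}N(V+F_s)\ge N(F)$.
\end{lemma}

\begin{proof}
By scaling, $N(V+F_s)=N(V_{1/s}+F)$. Let $u^s=u_{V_{1/s}+F}$, so that $|u^s|\le2$. For each $\eta$,
\[
u^s-u_F=-(I+R(|\eta|)F)^{-1}R(|\eta|)V_{1/s}u^s .
\]
We have $|R(|\eta|)V_{1/s}u^s|(x)\le2(R(0)|V|)(x/s)$, which is uniformly bounded and tends to $0$ for $x\ne0$. By dominated convergence in each term of the Neumann series, $u^s\to u_F$ pointwise for $x\ne0$. By \eqref{eq:Op}, $W_-(V_{1/s}+F)f\to W_-(F)f$ a.e.\ for every Schwartz $f$. Now apply Fatou's lemma.
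\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Start with $V^0=0$ and $\eps_1=\eps_0/4$. At step $j\ge1$, choose $F^j$ by Lemma~\ref{lem:bumps} with $\|F^j\|_{L^{3/2,1}}<\eps_j$ and $N(F^j)>j$. Set $V^j=V^{j-1}+F^j_{s_j}$, where $s_j$ is so small that
\[
N(V^j)>j,\qquad\supp F^j_{s_j}\subset\{|x|\ge j\},\qquad F^j_{s_j}(x)\le2^{-j}\la x\ra^{-2+1/j}.
\]
The first condition can be met by Lemma~\ref{lem:scales}. The last can be met because $\sup_x\la x\ra^{2-1/j}F^j_s(x)=O(s^{1/j})$ as $s\to0$. By lower semicontinuity, choose $\eps_{j+1}\le\eps_j/2$ so that $N>j$ within $L^{3/2,1}$-distance $2\eps_{j+1}$ of $V^j$.

The locally finite sum $V=\sum_jF^j_{s_j}$ is smooth and nonnegative. It has norm less than $\eps_0$ in $L^{3/2,1}$, and $V(x)\le C_\delta\la x\ra^{-2+\delta}$ for each $\delta>0$. Since $\|V-V^j\|_{L^{3/2,1}}<2\eps_{j+1}$, we have $N(V)>j$ for all $j$. So $W_-$, and with it $W_+$, is unbounded on $L^1$.
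\end{proof}

\end{document}
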